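# The homogeneous dual Ramsey theorem and the block sets conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dual Ramsey theorem for partitions into blocks of equal size, solving a problem of Kechris, Sokić and Todorčević. We also prove the block sets conjecture of Leader, Russell and Walters, with block size independent of the number of colours, as conjectured by Ivan, Leader and Walters. Naturally ordered finite measure algebras form a Ramsey class over every subfield of the reals, but not over the dyadic rationals. As an application, ordered affinely independent Euclidean metric spaces form a Ramsey class.

## 1. Introduction

The dual Ramsey theorem of Graham and Rothschild [GR] concerns colourings of partitions, or parameter words. Its infinite forms are due to Carlson and Simpson [CS] and Prömel and Voigt [PV], and were axiomatized by Dobrinen and Mijares [DM]. None of these theorems controls the sizes of the blocks it produces. We solve two problems that ask for such control.

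The first is Problem 7.3 of Kechris, Sokić and Todorčević [KST]. A *$k$-equipartition* is a partition into $k$ sets of equal size.

**Theorem 1.** *Let $k\mid m$ and $r\ge1$. There is a multiple $n$ of $m$ such that, for every $r$-colouring of the $k$-equipartitions of $[n]$, there is an $m$-equipartition all of whose coarser $k$-equipartitions have the same colour.*

We prove a more general statement. Fix a subfield $\mathbb K$ of $\mathbb R$. A *space* is a finite probability space whose weights are positive and lie in $\mathbb K$. A surjection $\phi$ between finite linearly ordered sets is *rigid* if $a<a'$ implies $\min\phi^{-1}(a)<\min\phi^{-1}(a')$. A *morphism* of linearly ordered spaces is a measure-preserving rigid surjection. Up to reversing the order of the atoms, morphisms are the duals of embeddings of naturally ordered measure algebras.

**Theorem 2.** *For ordered spaces $A,B$ and $r\ge1$ there is an ordered space $\Omega$ with the following property. For every $r$-colouring of the morphisms $\Omega\to A$ there is a morphism $u:\Omega\to B$ such that the maps $\phi u$, for morphisms $\phi:B\to A$, all have the same colour. If $\mathbb K=\mathbb Q$, then $\Omega$ can be taken uniform.*

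Theorem 1 is the case where $\mathbb K=\mathbb Q$ and $A,B$ are uniform.

For the second problem, let $A$ be a finite alphabet and let $\tau\in A^l$ be a word, called a *template*. Choose disjoint sets $I_1,\dots,I_l\subseteq[n]$ of size $d$, and fix a letter at every other position. Consider all words that have these fixed letters, are constant on each $I_i$, and whose values on $I_1,\dots,I_l$ form a rearrangement of $\tau$. They form a *block set of degree $d$*.

**Theorem 3.** *For every template $\tau$ there is $d\ge 1$ such that, for every $r$, there is $n$ for which every $r$-colouring of $A^n$ has a monochromatic block set of degree $d$ with template $\tau$.*

With $d$ allowed to depend on $r$, this is the block sets conjecture [LRW]. The stated form was conjectured in [ILW].

The proofs rest on two further new results, an identity in groups and a Ramsey theorem for Kneser graphs.

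**Theorem 4.** *For every finite group $G$ there are $d\ge1$ and $g_1,\dots,g_d\in G$ with the following property. For every group $\Gamma$ and every function $f:G\to\Gamma$ there are $c_0,\dots,c_d\in\Gamma$ such that*
$$c_0\,f(g_1x)\,c_1\cdots f(g_dx)\,c_d=1\qquad\text{for all }x\in G.$$

**Theorem 5.** *Let $1\le j\le K$, let $r\ge1$, and let $0<\gamma<1/K$ be rational. There is $N$, with $\gamma N$ an integer, such that the following holds. For every $r$-colouring of the ordered $j$-tuples of disjoint $\gamma N$-subsets of $[N]$, there are disjoint $\gamma N$-sets $S_1,\dots,S_K$ for which all $(S_{i_1},\dots,S_{i_j})$ with $i_1<\dots<i_j$ have the same colour.*

Section 8 shows that the dyadic version of Theorem 2, also proposed in [KST], is false. It also gives applications to Euclidean metric spaces and to topological dynamics.

### Previous results

An approximate version of Theorem 1 follows from concentration of measure [FLMT]. Mijares [Mi] announced the exact version, using [CS] and the approximation maps of [DM]. That argument is not valid as written, since the $n$ it produces does not depend on $r$. The problem is listed as open in [HK] and [BKT]. Pálvölgyi [Pa] recently obtained equal blocks covering almost all coordinates for actions of solvable groups. His Kneser-shift theorem equates the colours of two particular tuples in the setting of Theorem 5.

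The block sets conjecture was known for the templates $12^p3^q$ [LRW] and in the cases covered by solvable groups, such as $1234$ [Kr, KK]. An appendix to [Pa], which its author has not verified, treats $112233$ and $12345$. Independence of $d$ from $r$ was open already for $12^p3^q$ [ILW]. The geometric consequence of the conjecture, that transitive sets are Euclidean Ramsey, was proved in [OA]. That proof uses copies at arbitrarily small real scales, which are not available over a fixed finite alphabet.

### Tools and credits

Theorems 1–5 use Ramsey's theorem and the following three results.

* **Graham–Rothschild** [GR]. For finite ordered sets $A,B$ and $r\ge 1$ there is $H$ such that every $r$-colouring of the rigid surjections $[H]\to A$ is constant on $\{\phi\beta:\phi:B\to A\text{ a rigid surjection}\}$ for some rigid surjection $\beta:[H]\to B$.
* **Lovász** [Lo]. If $N\ge 2k$ and the $k$-subsets of $[N]$ are coloured with at most $N-2k+1$ colours, then two disjoint sets have the same colour.
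* **Minimal idempotents** [HS]. For a semigroup $W$, the semigroup $\beta W$ of ultrafilters has an idempotent $p$ such that $p(\beta W)p$ is a group with identity $p$.

Realizing free-group products by ultrafilters, and correcting discrepancies after averaging, are ideas used in [OA]. Lemma 6 is a finite form of the matching argument for loosely Bernoulli group extensions [ORW]. Lemma 8 uses Shelah's insensitivity argument [Sh], with blocks of equal mass as in [Pa]. Sections 5 and 7 use the partite construction of Nešetřil and Rödl [NR].

## 2. Proof of Theorem 4

### 2.1. An approximate identity

For a sequence $w=(h_1,\dots,h_J)$ in $G$, put $wx=(h_1x,\dots,h_Jx)$. Let $\operatorname{ed}(w,w')$ be the least number of single-letter insertions and deletions that turn $w$ into $w'$.

**Lemma 6.** *For every $\delta>0$ there is a sequence $w$, of some length $J\ge1$, with $\operatorname{ed}(wx,wx')\le\delta J$ for all $x,x'\in G$.*

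*Proof.* A one-letter sequence works for $\delta=2$. Suppose $w$ works for $\delta$, and let $n=|G|$. Let $u$ be the concatenation of the $n$ sequences $ws$, $s\in G$.

The sequences $ux$ and $ux'$ consist of these same $n$ blocks, possibly in different orders. Rotate each cyclically so that it begins with the block $w$. The rotations are at distance at most $(n-1)\delta J$. Deleting $nJ$ letters from the $t$-fold repetition of $ux$ leaves the $(t-1)$-fold repetition of its rotation, and likewise for $ux'$.

So the $t$-fold repetition of $u$ works for $(1-1/n)\delta+2/t$. Iterate with $t$ large. ∎

The rest of this section turns this approximate statement into an exact one.

### 2.2. A minimal counterexample

For $f\in\Gamma^G$ and $g\in G$, define the *translate* $f_g(x)=f(gx)$. Identify elements of $\Gamma$ with constant functions. By induction on $|G|$, we prove Theorem 4 together with the following statement.

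$(*)$ *For every group $\Gamma$, each submonoid of $\Gamma^G$ that contains the constants and is closed under translation is a group.*

Let $F$ be the free group on symbols $a(x)$, $x\in G\setminus\{1\}$, and put $a(1)=1$. Let $M$ and $H$ be the submonoid and the subgroup of $F^G$ generated by the constants and the translates $a_g$.

It suffices to prove $M=H$. In that case $a^{-1}$ is a product of constants and translates of $a$. Applying the homomorphism $a(x)\mapsto f(x)f(1)^{-1}$ expresses $f^{-1}$ as a product of constants and the corresponding translates of $f$. This gives $(*)$, and $ff^{-1}=1$ is the identity required in Theorem 4.

Call a normal subgroup $R$ of $F$ *good* if the image of $M$ in $(F/R)^G$ is a group. Equivalently, for each $m\in M$ there is $m'\in M$ with $m'm\in R^G$. We must show that the trivial subgroup is good. First,
$$R\text{ good}\quad\Longrightarrow\quad[R,R]\text{ good}.\tag{1}$$
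Indeed, if $u=m'm\in R^G$, then $\bigl(\prod_{g\ne1}u_g\bigr)u$ is constant modulo $[R,R]$. So $m$ has a left inverse in $M$ modulo $[R,R]$.

For an equivalence relation $\theta$ on the set $G$, let $R_\theta$ be the normal closure of $\{a(x)a(x')^{-1}:x\mathrel\theta x'\}$. List all equivalence relations as $\theta_0,\theta_1,\dots$, with nondecreasing numbers of classes. Then $R_{\theta_0}=F$ is good, and the last $R_\theta$ is trivial.

Suppose $M\ne H$. Then for some $i$ the subgroup $R=R_{\theta_0}\cap\dots\cap R_{\theta_{i-1}}$ is good, while $R\cap R_\theta$ is not, where $\theta=\theta_i$.

A *coordinate* is a pair $y=(x_y,R_y)\in G\times\{R,R_\theta\}$. It defines a homomorphism
$$\pi_y:H\to F/R_y,\qquad h\mapsto h(x_y)R_y.$$
Choose a minimal set $Y$ of coordinates such that the image $\bar M$ of $M$ in $\prod_{y\in Y}F/R_y$ is not a group. Bars denote images in this product. The constants map onto each factor, so $|Y|\ge2$.

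Let $K_y$ be the kernel of the $y$-th projection of $\bar H$. For $c\in F$, let $[c]_y$ be the element of the product with entry $cR_y$ at $y$ and $1$ elsewhere.

**Step 1.** *The elements $a(gx_y)a(gx_{y'})^{-1}$, for $g\in G$ and distinct $y,y'\in Y$, generate $F$.*

It suffices to show that the elements $x_y^{-1}x_{y'}$ generate $G$. The pairs $\{gx_y,gx_{y'}\}$ then form a connected graph on $G$, and $a(1)=1$.

If they do not generate $G$, all $x_y$ lie in a coset $x_0G_0$ of a proper subgroup. The functions $u\mapsto m(x_0u)$, for $m\in M$, form a submonoid of $F^{G_0}$ that contains the constants and is closed under translation. By induction it is a group. So is its homomorphic image $\bar M$, a contradiction.

**Step 2.** *There is a good $N$ such that $[c]_y\in\bar H$ for all $c\in N$ and $y\in Y$.*

Let $N$ be the $|Y|$-th derived subgroup of $R$. It is good by (1). If $R_y=R$ there is nothing to prove, so assume $R_y=R_\theta$. We claim that, for each $y'\ne y$, the $y$-th projection of $K_{y'}$ contains the image of $R$.

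If $R_{y'}=R$, use the constants in $R$. If $R_{y'}=R_\theta$, let $\theta'$ be the equivalence relation generated by $\theta$ and the pairs $(gx_y,gx_{y'})$. Then $\theta'\ne\theta$, since otherwise $\pi_y=\pi_{y'}$, contrary to minimality. So $\theta'$ precedes $\theta$ in the list, and $R\subseteq R_{\theta'}$. The image of $a_g\,a(gx_{y'})^{-1}$ lies in $K_{y'}$ and has $y$-th entry $a(gx_y)a(gx_{y'})^{-1}$. The $y$-th projection of $K_{y'}$ is normal, so it contains the image of $R_{\theta'}$. This proves the claim.

Normal subgroups satisfy $[L,L']\subseteq L\cap L'$. Taking commutators repeatedly, we find that the $y$-th projection of $\bigcap_{y'\ne y}K_{y'}$ contains the image of $N$, as required.

### 2.3. A dominating element

Let $P_y$ be the monoid of elements of $\bar M$ that are trivial outside $y$. It is invariant under conjugation by $\bar H$, because each such conjugation agrees on $P_y$ with conjugation by a constant.

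**Step 3.** *For all $h\in\bar H$ and $y\in Y$ there is $p\in P_y$ with $hp\in\bar M$.*

The elements $h$ with this property form a monoid, by the conjugation invariance of $P_y$. This monoid contains $\bar M$. For $m\in\bar M$, minimality of $Y$ gives $m'\in\bar M$ with $p=mm'\in P_y$, and then $m^{-1}p\in\bar M$. So the monoid also contains $\bar M^{-1}$, and equals $\bar H$.

Fix $z\in Y$. We next show that powers of a single element suffice.

**Step 4.** *There is $e\in F$ such that $\mathbf e=[e]_z$ lies in $P_z$ and, for every $h\in\bar H$, we have $h\mathbf e^k\in\bar M$ for all large $k$.*

Say that $p\in P_y$ *dominates* $h$ if $hp^k\in\bar M$ for some $k\ge0$, and hence for all larger $k$. Call $B\subseteq\bar H$ *bounded* if a single element of some $P_y$ dominates every member of $B$. We record three facts.

(a) Let $y\ne y'$. If $p\in P_y$ dominates $h$, and $q\in P_{y'}$ dominates $p^{-1}$, then $q$ dominates $h$. Indeed, $p$ and $q$ commute, so $hp^k(p^{-1}q^l)^k=hq^{kl}$. By Step 3, a bounded set can therefore be dominated from any prescribed coordinate.

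(b) Finite unions of bounded sets are bounded. If $p,p'\in P_y$, conjugation invariance gives $(pp')^k\in p^kP_y\cap p'^kP_y$. So $pp'$ dominates everything that $p$ or $p'$ dominates. In particular, finite sets are bounded.

(c) If $B\subseteq K_y$ and $B\cup B^{-1}$ is bounded, then $\langle B\rangle$ is bounded. To see this, dominate from the coordinate $y$, and note that $P_y$ commutes with $K_y$.

Write $h^c=\bar c^{-1}h\bar c$ and $B^L=\{h^c:h\in B,\ c\in L\}$. Call a subgroup $L\le F$ *tame* if $B^L$ is bounded whenever $B$ is. By (a), it suffices to check, for one $y$, that $\{p^{-1}\}^L$ is bounded for each $p\in P_y$. This is because $p^c$ dominates $h^c$ whenever $p$ dominates $h$.

Suppose $L$ is tame, and let $c=a(gx_y)a(gx_{y'})^{-1}$ be a generator from Step 1. We show that $\langle L,c\rangle$ is tame. The image $h$ of $a_g\,a(gx_{y'})^{-1}$ lies in $K_{y'}$ and has $y$-th entry $cR_y$. Let $p\in P_y\subseteq K_{y'}$. By tameness of $L$, (b) and (c), the subgroup
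$$D=\langle p,\{h\}^L\rangle\le K_{y'}$$
is bounded.

Let $L'$ be generated by the $L$-conjugates of $c$. Every $c'\in L'$ has the same $y$-th entry as some element of $D$. Since $p$ is trivial outside $y$, it follows that $(p^{-1})^{c'}\in D$. So $L'$ is tame, and hence so is $\langle L,c\rangle=L'L$.

Starting from the trivial subgroup and adding the finitely many generators, we conclude that $F$ is tame.

Let $D_0\le K_z$ be generated by the $F$-conjugates of the images of $a_g\,a(gx_z)^{-1}$, $g\in G$. It is bounded by (c). We have $\bar H=\bar FD_0$ and $\bar F\subseteq\bar M$, so $\bar H$ is bounded. This proves Step 4.

**Step 5.** *There is $b\in M\cap N^G$ such that $\overline{b_g}\,\mathbf e^{-1}\in\bar M$ for every $g\in G$.*

For a fixed $g$, the condition $\overline{b_g}\,\mathbf e^{-1}\in\bar M$ is preserved when $b$ is multiplied on the left by an element of $M$. It can also be achieved in this way. Choose $m\in M$ with
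$$\overline{m_g}=\overline{b_g}\,\mathbf e\,\overline{b_g}^{\,-1}\in P_z.$$
Then $\overline{(mb)_g}\,\mathbf e^{-1}=\overline{b_g}\in\bar M$. Start with $b=1$ and treat each $g$ in turn. Since $N$ is good, one more left multiplication puts $b$ in $N^G$.

### 2.4. The contradiction

For $u,v\in F$, write $u\preceq v$ if $[u^{-1}v]_z\in\bar M$. This is a preorder, invariant under multiplication on both sides.

If a negative power of $\mathbf e$ lay in $\bar M$, Step 4 would give $\bar M=\bar H$. So $e^i\preceq e^j$ holds exactly when $i\le j$. By Steps 2 and 4 there is an integer $C$ with $e^{-C}\preceq b(x)\preceq e^C$ for all $x\in G$.

A *scheme* is a formal product
$$U=e^{k_0}b_{g_1}e^{k_1}\cdots b_{g_L}e^{k_L},\qquad L\ge1,\quad k_i\in\mathbb Z.$$
Its *skeleton* is $(g_1,\dots,g_L)$, and its *weight* is $\operatorname{wt}U=\sum k_i$. For every $x$,
$$e^{\operatorname{wt}U-CL}\preceq U(x)\preceq e^{\operatorname{wt}U+CL}.$$

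A *comparison* is a pair $(U,V)$ of schemes with the same skeleton such that $U(x)\preceq V(x)$ for all $x$. Its *gain* is $(\operatorname{wt}U-\operatorname{wt}V)/L$. By the displayed bounds, every gain is at most $2C$. The comparison $(b,b)$ has gain $0$. We obtain a contradiction by showing that any gain can be increased by at least $1/2$.

Let $(U,V)$ be a comparison. Multiply both schemes on the right by the same power of $e$, so that $\operatorname{wt}V=0$. Then $V$ takes its values in $N$. By Steps 2 and 4, there is an integer $Q\ge1$ with
$$[V(g)^{\pm1}]_y\,\mathbf e^Q\in\bar M\qquad(g\in G,\ y\ne z).\tag{2}$$

Let $V^-$ be the scheme obtained from $V$ by inserting $e^{-1}$ after each $b_{g_i}$. Its weight is $-L$. For $g\in G$, take the product defining $\overline{V_g}$ and insert $\mathbf e^{-1}$ after each factor $\overline{b_{g_ig}}$. By Step 5, the result $m_g$ lies in $\bar M$. Its entry at $y\ne z$ is $V(gx_y)$, and its entry at $z$ is $V^-(gx_z)$.

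Take $(h_1,\dots,h_J)$ from Lemma 6 with $\delta=1/(2Q|G||Y|)$. Fix $x\in G$, put $s=xx_z^{-1}$, and consider the product $m_{h_1s}\cdots m_{h_Js}$. Its entry at $y\ne z$ is $\prod_jV(h_jsx_y)$. By inserting at most $\delta J$ elements of the form (2) before, between or after the factors, we can change this entry to
$$T(x)=\prod_{j=1}^JV(h_jx).$$
Here the deletion of a letter is carried out by inserting its inverse next to it.

Do this for every $y\ne z$. We obtain an element of $\bar M$ with entry $T(x)$ at each $y\ne z$. Its entry at $z$ is
$$e^{l_0(x)}V^-(h_1x)\,e^{l_1(x)}\cdots V^-(h_Jx)\,e^{l_J(x)},\tag{3}$$
where $l_j(x)\ge0$ and $\sum_jl_j(x)\le Q|Y|\delta J=J/(2|G|)$. Multiplying on the left by the constant $T(x)^{-1}$ shows that $T(x)$ is $\preceq$ the element (3).

Put $l_j=\sum_xl_j(x)$, and define
$$U'=U_{h_1}\cdots U_{h_J},\qquad V'=e^{l_0}V^-_{h_1}e^{l_1}\cdots V^-_{h_J}e^{l_J}.$$
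These schemes have the same skeleton, of length $JL$, and $U'(x)\preceq T(x)\preceq V'(x)$ for every $x$. Their weights satisfy
$$\operatorname{wt}U'=J\operatorname{wt}U,\qquad \operatorname{wt}V'\le-JL+J/2.$$
So the gain has increased by at least $1-1/(2L)\ge1/2$. This contradiction proves Theorem 4. ∎

## 3. Proof of Theorem 3

Let $W$ be the monoid of finite words over $A$. The product in $\beta W$ is given by
$$C\in pq\iff\{u:\{v:uv\in C\}\in q\}\in p.$$
Choose an idempotent $p$ for which $\Gamma=p(\beta W)p$ is a group.

Let $G$ be the symmetric group on $[l]$. For $x\in G$, let $\tau^x$ be the word whose $i$-th letter is $\tau_{x^{-1}(i)}$. Apply Theorem 4 to $f(x)=p\,\tau^xp$. Since $c_ip=pc_i=c_i$, we get
$$c_0\,\tau^{g_1x}c_1\cdots\tau^{g_dx}c_d=p\qquad(x\in G),$$
where $d$ depends only on $l$.

Given a finite colouring of $W$, let $C$ be the colour class that belongs to $p$. Unfold the product of ultrafilters from the left. Since $G$ is finite, we can choose words $u_0,\dots,u_d$ successively so that
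$$u_0\,\tau^{g_1x}u_1\cdots\tau^{g_dx}u_d\in C\qquad\text{for all }x\in G.$$
The letter of $\tau^{gx}$ at position $g(i)$ is the $i$-th letter of $\tau^x$. So these words form a block set of degree $d$: the set $I_i$ consists of position $g_j(i)$ in the $j$-th displayed copy of the template, for $j=1,\dots,d$.

If no $n$ worked for some $r$, the union of bad $r$-colourings of the sets $A^n$ would contradict what we have just proved. ∎

## 4. Ramsey laws

Theorem 3 gives equal blocks, but almost all positions may be fixed. Sections 4–6 reduce the proportion of fixed positions.

Let $A$ and $X$ be nonempty finite sets. A family $(v_x)_{x\in X}$ of words in $A^n$ has $n$ *columns* $(v_x(i))_{x\in X}\in A^X$. Its *law* is the empirical distribution of these columns. Write $\bar a$ for the constant column with value $a$, and $\delta_t$ for the point mass at $t$.

A probability measure $\mu$ on $A^X$ is *$r$-Ramsey* if, for some $n$, every $r$-colouring of $A^n$ has a monochromatic family with law $\mu$. We call $n$ a *witness*. Repeating letters shows that multiples of witnesses are witnesses. The measure is *Ramsey* if it is $r$-Ramsey for every $r$. Each $\delta_{\bar a}$ is Ramsey.

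**Lemma 7.** *If $\mu$ and $\nu$ are Ramsey, then so are $\mu\otimes\nu$, viewed on $(A^2)^X$, and $(\mu+\nu)/2$.*

*Proof.* Let $n$ be a witness for $\mu$ with $r$ colours, and $n'$ a witness for $\nu$ with $r^{|A|^n}$ colours. Given an $r$-colouring $\chi$ of $A^n\times A^{n'}$, first choose a family $(v'_x)$ with law $\nu$ on which the function $\chi(\cdot,v'_x)$ does not depend on $x$. Then choose a family $(v_x)$ with law $\mu$ on which that function is constant. All pairs $(v_x,v'_x)$ have the same colour.

Apply this to colourings induced by the map $(v,v')\mapsto(v(i),v'(j))_{i,j}\in(A^2)^{nn'}$. This gives $\mu\otimes\nu$. Reading the same words as elements of $A^{2nn'}$ gives $(\mu+\nu)/2$. ∎

**Lemma 8.** *Let $\mu$ be Ramsey and let $a\ne b$ be letters. Let $t,t',s,s'\in A^X$ be such that, for each $x$, the pairs $(t_x,t'_x)$ and $(s_x,s'_x)$ are either equal, or are $(a,b)$ and $(b,a)$ in some order. Then, for rational $0\le\epsilon\le\mu(t)\mu(t')/2$ and $0<\eta<1$, the measure*
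$$(1-\eta)\bigl(\mu+\epsilon(\delta_s+\delta_{s'}-\delta_t-\delta_{t'})\bigr)+\tfrac\eta2(\delta_{\bar a}+\delta_{\bar b})$$
*is Ramsey.*

*Proof.* Fix $r$. Let $n$ be a witness for $\mu\otimes\mu$ with $2\epsilon n\in\mathbb Z$. Choose $N_1,\dots,N_n$ successively so that $k_i=(1-\eta)N_i/2$ is an integer and
$$\eta N_i\ge r^{|A|^{2(N_1+\dots+N_{i-1}+n)}}.$$
Put $N=\prod N_i$. Embed $\prod_i(A^2)^{N_i}$ in $A^{2nN}$ by repeating each entry of the $i$-th factor $N/N_i$ times. Fix an $r$-colouring of $A^{2nN}$.

For disjoint $k_i$-sets $S_i,S_i'\subseteq[N_i]$, define $\sigma_i:A^2\to(A^2)^{N_i}$ as follows. The word $\sigma_i(c,c')$ equals $(c,c')$ on $S_i$, equals $(c',c)$ on $S'_i$, and equals $(a,b)$ elsewhere.

We choose these sets for $i=n,\dots,1$. At stage $i$, associate to a $k_i$-set $S$ the word equal to $(b,a)$ on $S$ and $(a,b)$ elsewhere. Colour $S$ by the list of colours obtained by placing this word in factor $i$, arbitrary words in the earlier factors, and arbitrary values of $\sigma_{i+1},\dots,\sigma_n$ in the later factors. Lovász's theorem gives disjoint $S_i,S'_i$ with the same list.

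The map $\sigma=(\sigma_1,\dots,\sigma_n)$ now induces a colouring of $(A^2)^n$ that is unchanged when an entry $(a,b)$ is replaced by $(b,a)$, or conversely. Take a monochromatic family with law $\mu\otimes\mu$. Replace $2\epsilon n$ of its columns equal to $(t,t')$ by $(s,s')$. The family remains monochromatic.

Under $\sigma$, a column $(q,q')$ contributes
$$\tfrac{1-\eta}{2n}(\delta_q+\delta_{q'})+\tfrac\eta{2n}(\delta_{\bar a}+\delta_{\bar b})$$
to the law. Summing over the columns gives the stated measure. ∎

Let $P$ be a graph whose vertices are partitioned into independent classes $V_1,\dots,V_j$. Let $X$ be its set of $j$-cliques. Assume that $X\neq\emptyset$ and that every vertex lies in a member of $X$.

Put $A=\{0,\dots,j\}$. Encode an independent set $I$ by the column whose entry at $x$ is $i$ if $I$ contains the vertex of $x$ in $V_i$, and is $0$ if $I\cap x=\emptyset$. This encoding is injective. The constant columns encode $\emptyset,V_1,\dots,V_j$.

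**Lemma 9.** *Let $0<\gamma<1/j$. Let $\mu^*$ be a probability measure on the independent sets of $P$ that is positive on each of them and includes each vertex with probability $\gamma$. Then $\mu^*$ is a limit of Ramsey measures supported on independent sets.*

*Proof.* Let $\mathcal C$ be the set of those limits that include each vertex with probability $\gamma$. It is compact. By Lemma 7 it is convex and contains
$$\mu_0=(1-j\gamma)\delta_\emptyset+\gamma\sum_i\delta_{V_i}.$$
Choose $\mu\in\mathcal C$ minimizing the relative entropy $\sum_I\mu(I)\log\rho(I)$, where $\rho=\mu/\mu^*$. Then $\rho(\emptyset)>0$, since otherwise the derivative in the direction of $\mu_0$ would be $-\infty$.

Suppose $u\notin I\cup I'$ and that $I+u=I\cup\{u\}$ and $I'+u$ are independent. Lemma 8 applies to
$$(t,t')=(I+u,I'),\qquad(s,s')=(I,I'+u).$$
Indeed, at cliques containing $u\in V_i$ the pair of entries changes from $(i,0)$ to $(0,i)$, and at other cliques it does not change.

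If $\mu(t)\mu(t')>0$, passing to limits in Lemma 8 shows that $\mu+\epsilon(\delta_s+\delta_{s'}-\delta_t-\delta_{t'})\in\mathcal C$ for small $\epsilon>0$. Minimality therefore gives
$$\rho(I+u)\rho(I')\le\rho(I)\rho(I'+u).$$
This inequality is trivial when $\mu(t)\mu(t')=0$. Interchanging $I$ and $I'$ shows that equality always holds.

Taking $I'=\emptyset$ gives $\rho(I)=\rho(\emptyset)\prod_{u\in I}\lambda_u$, where $\lambda_u=\rho(\{u\})/\rho(\emptyset)$. Each $\lambda_u$ is positive because $u$ is included with positive probability. So $\log\rho(I)$ is an affine function of the indicator vector of $I$. Since $\mu$ and $\mu^*$ have the same vertex probabilities,
$$\sum_I\bigl(\mu(I)-\mu^*(I)\bigr)\log\frac{\mu(I)}{\mu^*(I)}=0.$$
Each term is nonnegative and vanishes only if $\mu(I)=\mu^*(I)$. Hence $\mu^*=\mu\in\mathcal C$. ∎

## 5. Proof of Theorem 5

By Ramsey's theorem, choose $R$ such that every $r$-colouring of the $j$-subsets of $[R]$ has a monochromatic $K$-set.

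In this section, a *picture* is a finite graph with independent vertex classes $V_1,\dots,V_R$ that has a random independent set containing each vertex with probability greater than $\gamma$. A *map* of pictures is a graph homomorphism that preserves the classes. For $E\subseteq[R]$, an *$E$-clique* is a clique consisting of one vertex from each class indexed by $E$.

Let $P_0$ be a disjoint union of $K$-cliques, one for each $K$-set of classes. Choosing one vertex uniformly from each clique shows that $P_0$ is a picture.

**Claim.** *For every picture $P$ and every $j$-set $E\subseteq[R]$ there is a picture $P'$ with the following property. For each $r$-colouring of the $E$-cliques of $P'$, some map $P\to P'$ sends all $E$-cliques to cliques of one colour.*

*Proof.* Let $V$ be the union of the $E$-cliques of $P$. We may assume that $V\neq\emptyset$.

Mix the law of the random independent set $\mathbf I$ with a small multiple of the uniform distribution on all independent sets. Then delete vertices independently with suitable probabilities. In this way we arrange that $\mathbf I$ takes every possible value with positive probability, and contains each vertex with the same probability $\gamma'\in(\gamma,1/K)$.

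Apply Lemma 9 to $P[V]$, with the nonzero letters indexed by $E$. We get a Ramsey measure $\mu$ on independent sets whose total variation distance from the law of $\mathbf I\cap V$ is less than $\gamma'-\gamma$. Let $n$ be a witness for $r$ colours.

Let $Q$ be the graph with vertices $(i,S)$, where $i\in E$, $S\subseteq[n]$ and $|S|>\gamma n$. The vertex $(i,S)$ lies in class $i$. Two vertices in different classes are adjacent if their sets are disjoint. An $E$-clique of $Q$ can be viewed as a word in $(\{0\}\cup E)^n$.

Each sequence $(I_1,\dots,I_n)$ of independent sets with empirical law $\mu$ defines a map
$$g:P[V]\to Q,\qquad g(v)=(i,\{\omega:v\in I_\omega\})\quad(v\in V\cap V_i).$$
The images of the $E$-cliques form the family of words with columns $I_1,\dots,I_n$. By the choice of $n$, every $r$-colouring makes this family monochromatic for some $g$.

Form $P'$ from $Q$ by adding a new copy of $P-V$ for each $g$. Join the copy of $w$ to $g(v)$ whenever $wv$ is an edge of $P$ with $v\in V$. Each $g$ then extends to a map $P\to P'$.

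It remains to construct a random independent set of $P'$. Choose $\omega\in[n]$ uniformly, and take all vertices $(i,S)$ with $\omega\in S$. In the copy belonging to $g$, take a sample of $\mathbf I\setminus V$ conditioned on $\mathbf I\cap V=I_\omega$. The resulting set is independent, since $g(v)$ is taken exactly when $v\in I_\omega$. Vertices of $Q$ are taken with probability greater than $\gamma$ by definition. The other vertices are too, by the total variation bound. ∎

Starting from $P_0$, apply the Claim once for each $j$-set $E$, and call the final picture $P^*$. We may take the law of its random independent set to be rational. After random deletions, each vertex has probability exactly $\gamma$. Realize this law uniformly on a set $[N]$. Each vertex of $P^*$ then corresponds to a $\gamma N$-subset of $[N]$, and adjacent vertices correspond to disjoint sets.

A colouring as in Theorem 5 now colours the $j$-cliques of $P^*$, with their vertices listed in the order of the classes. Using the Claim backwards, we obtain a map $P_0\to P^*$ under which the colour of an $E$-clique depends only on $E$. By the choice of $R$, one of the $K$-cliques of $P_0$ gives the required sets. ∎

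## 6. A Hales–Jewett theorem with prescribed law

Call a measure on $A^X$ *balanced* if its $|X|$ marginals on $A$ are equal. Say that it has *positive diagonal* if every constant column has positive measure.

**Theorem 10.** *Every rational balanced probability measure with positive diagonal is Ramsey.*

For measures of full support, results of this kind go back to Frankl and Rödl [FR]. Here any nonconstant columns may be forbidden.

We call a nonzero finite measure $r$-Ramsey if its normalization is.

**Lemma 11.** *Let $\mu$ be rational and balanced, with $\mu(\bar a)>0$. If $\mu+\lambda\delta_{\bar a}$ is $r$-Ramsey for some rational $\lambda\ge0$, then $\mu$ is $r$-Ramsey.*

*Proof.* Assume that $\mu$ has total mass $1$ and that $\mu\ne\delta_{\bar a}$. Let $n$ be a witness for $\mu'=(\mu+\lambda\delta_{\bar a})/(1+\lambda)$, and put $\gamma=(1+\lambda)/n$.

A family in $A^n$ with law $\mu'$ has exactly $K=(1-\mu(\bar a))/\gamma$ columns different from $\bar a$. Note that $\gamma<1/K$. By balance, all its words have the same number $j$ of letters different from $a$. This number is determined by $\mu'$ and $n$, and $1\le j\le K$.

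Take $N$ from Theorem 5 for $j,K,\gamma$ and $r^{|A|^j}$ colours. Let $\chi$ be an $r$-colouring of $A^N$. Colour a tuple $(T_1,\dots,T_j)$ of disjoint sets by the function that sends $(a_1,\dots,a_j)\in A^j$ to the $\chi$-colour of the word equal to $a_i$ on $T_i$ and to $a$ elsewhere. We obtain disjoint sets $S_1,\dots,S_K$ whose increasing $j$-tuples all give the same function $\psi:A^j\to[r]$.

If a word in $A^n$ has exactly $j$ letters different from $a$, colour it by applying $\psi$ to the sequence of these letters. Colour the other words arbitrarily. There is a monochromatic family with law $\mu'$.

Copy its $K$ columns different from $\bar a$, in order, onto $S_1,\dots,S_K$, and put $\bar a$ everywhere else. The resulting family in $A^N$ is $\chi$-monochromatic. Each column $t\ne\bar a$ has frequency $\gamma n\mu'(t)=\mu(t)$, so the law is $\mu$. ∎

*Proof of Theorem 10.* Fix $\mu$ and $r$. Choose a family $(v_x)$ in some $A^l$ with law $\mu$. By balance, its words are rearrangements of a single template $\tau$. Let $l_a$ be the number of occurrences of $a$ in $\tau$. Take $d$ and $n$ from Theorem 3.

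Extend each $w\in A^n$ to a word $\hat w\in A^{|A|n}$ in which every letter occurs $n$ times, by appending the missing letters in a fixed alphabetical order. Members of one block set receive the same suffix.

Given an $r$-colouring $\chi$ of $A^{|A|n}$, take a block set that is monochromatic for $w\mapsto\chi(\hat w)$. Consider the extensions of its members corresponding to the words $v_x$. Their columns are counted by the measure
$$dl\,\mu+\sum_{a\in A}(n-dl_a)\,\delta_{\bar a}.$$
This measure does not depend on $\chi$, so it is $r$-Ramsey. Apply Lemma 11 once for each letter. ∎

## 7. Proof of Theorem 2

**Lemma 12.** *Let $\mu$ be a $\mathbb K$-valued balanced probability measure on $A^X$ with positive diagonal, and let $r\ge1$. There is a space $\Omega_0$, with points $o_a$ for $a\in A$, such that every $r$-colouring of*
$$\{v:\Omega_0\to A\ \mid\ v(o_a)=a\text{ for all }a\}$$
*has a monochromatic family with joint law $\mu$.*

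*Proof.* For small rational $\epsilon>0$, the normalization of $\mu-\epsilon\sum_a\delta_{\bar a}$ gives each constant column mass at least $\epsilon$. The balanced probability measures with this property form a rational polytope. By Carathéodory's theorem,
$$\mu=\epsilon\sum_a\delta_{\bar a}+\sum_{i=1}^s\lambda_i\mu_i,$$
where $\lambda_i>0$ and the $\mu_i$ are affinely independent vertices of the polytope. Affine independence gives $\lambda_i\in\mathbb K$.

By Theorem 10, we can choose successive witnesses $n_i$ for $\mu_i$ with $r^{|A|^{n_1+\dots+n_{i-1}}}$ colours. Let $\Omega_0$ consist of the points $o_a$, each of weight $\epsilon$, together with $n_i$ points of weight $\lambda_i/n_i$ for each $i$. Choose families with laws $\mu_s,\dots,\mu_1$, in that order, as in Lemma 7, and concatenate them. ∎

Now let $A,B,r$ be as in Theorem 2, and let $\mathcal F$ be the set of morphisms $B\to A$. Take $H$ from the Graham–Rothschild theorem for the underlying ordered sets.

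In this section, a *picture* is an unordered space $\Omega$ with a finite family of measure-preserving maps $u_i:\Omega\to B$. Each $u_i$ is *labelled* by a rigid surjection $\beta_i:[H]\to B$. We require that each $h\in[H]$ has an *anchor*, meaning a point $\omega_h\in\Omega$ with $u_i(\omega_h)=\beta_i(h)$ for all $i$.

The initial picture is a power of $B$, with one coordinate projection for each label. It has anchors because the product measure has full support.

**Claim.** *For every picture $\Omega$ and rigid surjection $\alpha:[H]\to A$ there is a picture $\Omega'$ with the following property. For every $r$-colouring of the maps $\Omega'\to A$ there is a measure-preserving $p:\Omega'\to\Omega$ such that:*

1. *each $u_ip$ belongs to the new picture with label $\beta_i$;*
2. *all maps $\phi u_ip$ with $\phi\in\mathcal F$ and $\phi\beta_i=\alpha$ have the same colour.*

*Proof.* Let $X=\{(i,\phi):\phi\in\mathcal F,\ \phi\beta_i=\alpha\}$. We may assume that $X\neq\emptyset$. Let $\mu$ be the joint law of $(\phi u_i)_{(i,\phi)\in X}$. Each marginal is the measure on $A$, so $\mu$ is balanced. The anchor $\omega_h$ gives the constant column with value $\alpha(h)$, and $\alpha$ is onto. So $\mu$ has positive diagonal.

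Take $\Omega_0$ from Lemma 12. Let $\mathcal V$ be the finite set of all families $v=(v_x)_{x\in X}$ on $\Omega_0$ with law $\mu$ and with $v_x(o_a)=a$ for all $x,a$.

Choose $o\in\Omega_0$ at random. Given $o$, choose points $\omega^v\in\Omega$ independently for $v\in\mathcal V$, with $\omega^v$ conditioned on
$$\phi u_i(\omega^v)=v_{(i,\phi)}(o)\qquad\text{for all }(i,\phi)\in X.\tag{4}$$
Let $\Omega'$ be the space of outcomes $(o,(\omega^v)_v)$ of positive probability. Its weights lie in $\mathbb K$. Since $v$ has law $\mu$, the projection $p^v$ onto the coordinate $\omega^v$ is measure-preserving.

Equip $\Omega'$ with all the maps $u_ip^v$, labelled by $\beta_i$. An anchor for $h$ is the outcome with $o=o_{\alpha(h)}$ and $\omega^v=\omega_h$ for every $v$.

Given a colouring, apply Lemma 12 to the maps that depend only on $o$. Some $v\in\mathcal V$ is monochromatic. By (4), the projection $p=p^v$ is as required. ∎

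Apply the Claim once for each $\alpha$, and let $\Omega$ be the final picture. Split its points so that the anchors $\omega_1,\dots,\omega_H$ can be chosen distinct. If $\mathbb K=\mathbb Q$, split further so that $\Omega$ is uniform. Splitting preserves the properties above.

Order $\Omega$ so that it begins with $\omega_1,\dots,\omega_H$. Each map of the picture agrees on this initial segment with its label, which is a rigid surjection. So each map of the picture is a morphism.

Given a colouring of the morphisms $\Omega\to A$, extend it arbitrarily to all maps. Use the Claim backwards, down to the initial picture. We obtain a morphism $u_\beta:\Omega\to B$ for every label $\beta$, such that the colour of $\phi u_\beta$, for $\phi\in\mathcal F$, depends only on $\phi\beta$.

This defines a partial colouring of the rigid surjections $[H]\to A$. Extend it arbitrarily. The Graham–Rothschild theorem gives a $\beta$ for which all $\phi u_\beta$ have the same colour. This proves Theorem 2, and hence Theorem 1. ∎

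## 8. Sharpness and applications

### 8.1. The dyadic statement is false

One of the statements proposed in [KST] is that naturally ordered finite *dyadic* measure algebras form a Ramsey class; see also [HK, §8.1.4]. A dyadic witness could be refined to a uniform witness whose size is a power of $2$. The following proposition rules this out.

**Proposition 13.** *For $k=4$, $m=16$ and $r=3$, every $n$ satisfying Theorem 1 is divisible by $3$.*

*Proof.* Let $T(U_1,U_2,U_3)$ count the increasing triples in $U_1\times U_2\times U_3$. List the parts of a $4$-equipartition as $U_0,\dots,U_3$, in order of their minima, and colour it by $T(U_1,U_2,U_3)\bmod3$.

Suppose a $16$-equipartition, with blocks of size $d$, has all its coarser $4$-equipartitions of one colour. Order its blocks by their minima, and call the last five $D_1,\dots,D_5$. Group the other eleven into sets $C_0,C_1,C_2,C_3$ consisting of $2,3,3,3$ blocks, with the $(i+1)$-st block in $C_i$.

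For distinct $p_1,p_2,p_3\in[5]$, put $U_i=C_i\cup D_{p_i}$ for $i=1,2,3$, and let $U_0$ be the complement of their union. These $60$ equipartitions have the same colour, so the sum of their values of $T$ is divisible by $3$.

Expand this sum using the additivity of $T$ in each argument. A term involving some $C_i$ does not depend on $p_i$, which has three possible values once the other two indices are fixed. Such terms contribute a multiple of $3$. The remaining terms give
$$\sum T(D_{p_1},D_{p_2},D_{p_3})=\binom53d^3=10d^3.$$
Hence $3\mid d$. ∎

### 8.2. Euclidean metric spaces

The next result answers a question from [KPT] and [NVT], recorded as Question 8.4 in [HK].

**Corollary 14.** *Finite linearly ordered affinely independent Euclidean metric spaces form a Ramsey class.*

*Proof.* Let $\mathbf A\subseteq\mathbf B=\{p_1<\dots<p_m\}$ be such spaces, and put $D_{ij}=\|p_i-p_j\|^2$. Affine independence means that $D$ is negative definite on vectors with sum zero. So $(1-sD_{ij})$ is positive definite for small $s>0$. For small $\epsilon>0$, so is the matrix $\Sigma$ with diagonal entries $1$ and other entries $1-s(D_{ij}-\epsilon)$.

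Let $Z$ be a standard Gaussian. Choose an odd step function $q$ with finitely many values, with $\mathbb E\,q(Z)^2=1$ and with $\|q(Z)-Z\|_2$ small. Put $\kappa(\rho)=\mathbb E\,q(Z)q(Z')$, where $(Z,Z')$ is a standard Gaussian pair with correlation $\rho$.

The function $\kappa$ is continuous, fixes $\pm1$, and is uniformly close to the identity. It therefore has a right inverse $\psi$ on $[-1,1]$ that fixes $1$ and is uniformly close to the identity. For a good enough choice of $q$, the matrix $(\psi(\Sigma_{ij}))$ is positive definite. Let $(Z_i)$ be a centred Gaussian vector with this covariance.

Let $V$ be the support of the law of $q(Z)$. The law of $(q(Z_i))_i$ has full support on $B=V^m$. With the lexicographic order, $B$ is an ordered space over $\mathbb K=\mathbb R$. Its coordinate functions satisfy
$$\|\xi_i-\xi_j\|_2^2=2s(D_{ij}-\epsilon)\qquad(i\ne j).$$
For every ordered copy of $\mathbf A$ in $\mathbf B$, projection onto the corresponding coordinates is a morphism to one and the same ordered space $A=V^{|\mathbf A|}$.

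Take $\Omega$ from Theorem 2. Order $\mathbf C=V^\Omega$ lexicographically, and give distinct $f,f'\in\mathbf C$ the squared distance $\|f-f'\|_2^2/(2s)+\epsilon$. This metric space is Euclidean and affinely independent, because the term $\epsilon$ is realized by adding a separate orthogonal vector to each point.

For $i<j$, the first point of $B$ at which $\xi_i\ne\xi_j$ has $\xi_i<\xi_j$. By rigidity, every morphism $u:\Omega\to B$ therefore gives an ordered isometric copy $(\xi_iu)_i$ of $\mathbf B$ in $\mathbf C$. In the same way, morphisms $\Omega\to A$ give copies of $\mathbf A$. A colouring of the copies of $\mathbf A$ in $\mathbf C$ thus colours these morphisms, and Theorem 2 supplies a monochromatic copy of $\mathbf B$. ∎

### 8.3. A universal minimal flow

Let $\mathbf M$ be the Fraïssé limit of the finite rational measure algebras.

**Corollary 15.** *The universal minimal flow of $\operatorname{Aut}(\mathbf M)$ is the space of linear orders on $\mathbf M$ that are natural on every finite subalgebra. In particular, it is metrizable.*

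*Proof.* By [KPT], the universal minimal flow is the space of admissible orders whenever the ordered class is a reasonable Fraïssé class with the Ramsey and ordering properties.

The naturally ordered rational measure algebras form a countable hereditary class. Products give joint embedding. Theorem 2 gives the Ramsey property, which together with joint embedding implies amalgamation. The class is reasonable because a measure-preserving map onto an ordered space can be made rigid by ordering its domain.

For the ordering property, every ordering of a given rational space is the image of one fixed uniform space under a morphism, and all orderings of that uniform space are isomorphic. ∎

Finally, Bourneuf, Kiladjian and Thomassé [BKT] showed that the statement of Theorem 1 implies their near-spanning radial Ramsey conjecture. That conjecture therefore holds as well.
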